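\documentclass[12pt]{article}
\usepackage[margin=2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\theoremstyle{remark}
\newtheorem{df}[prop]{Definition}
\newtheorem{rmk}[prop]{Remark}
\numberwithin{equation}{section}

\def\TT{\mathbb T}
\def\RR{\mathbb R}
\def\ZZ{\mathbb Z}
\def\EE{\mathbb E}
\def\ii{\mathrm i}
\def\cL{\mathcal L}
\def\cM{\mathcal M}
\def\cT{\mathcal T}
\def\cK{\mathcal K}
\def\cS{\mathcal S}
\def\cD{\mathcal D}
\def\cW{\mathcal W}
\def\cH{\mathcal H}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\lev}{lev}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title{Exponential mixing and square-root cancellation\\ in stationary ensembles of hyperbolic flows}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

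\begin{abstract}
A smooth Anosov or Axiom A flow, in arbitrary dimension, is reparametrised by a smooth stationary Gaussian process. We prove that almost every flow obtained in this way mixes exponentially with respect to all H\"older equilibrium states. In particular, exponential mixing is $C^\infty$-dense among transitive Anosov flows. We also prove that the zeta function has finitely many zeros and poles in each half-plane $\re s\ge h/2+\epsilon$, where $h$ is the entropy, and that the prime orbit theorem holds with a square-root error term. Local non-determinism of the process takes the place of the usual assumptions on the invariant foliations.
\end{abstract}

\section{Introduction}

Let $X$ be a $C^\infty$ vector field on a closed manifold $M$ of arbitrary dimension $d+1$. Let $\Lambda$ be a basic set of its flow $\varphi_t$, i.e.\ a compact, transitive, locally maximal hyperbolic set which has no fixed points and is not a single closed orbit. The main example is a transitive Anosov flow, for which $\Lambda=M$. For a positive function $a\in C^\infty(M)$, denote by $\psi_t$ the flow of $X/a$. It has the same orbits as $\varphi_t$, and traverses the segment $\gamma=\varphi_{[0,t]}p$ in time
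\begin{equation}\label{eq:time}
\int_\gamma a=\int_0^t a(\varphi_u p)\,du~.
\end{equation}
Every H\"older function $\phi$ on $\Lambda$ has a pressure $\Pr(\phi)$ and a unique equilibrium state $\mu$ with respect to $\psi_t$. These states include the measure of maximal entropy and, for attractors, the Sinai--Ruelle--Bowen measure. We say that $\mu$ mixes exponentially if for every $\kappa\in(0,1)$ there are $C,c>0$ such that
\begin{equation}\label{eq:mix}
\left|\int (F\circ\psi_t)\,G\,d\mu-\int F\,d\mu\int G\,d\mu\right|\le Ce^{-ct}\|F\|_{C^\kappa}\|G\|_{C^\kappa}~,\qquad t\ge0~.
\end{equation}

The problem of establishing (\ref{eq:mix}) goes back to \cite{BR}. Mixing alone does not imply it \cite{Ru83,Po}. Following \cite{Ch}, exponential mixing was proved in \cite{D98a} for Anosov flows with $C^1$, jointly non-integrable foliations, and in \cite{Li} for contact Anosov flows. For Anosov flows in dimension three, it was proved for generic volume-preserving flows in \cite{Ts18a}, and then for all smooth mixing flows and all equilibrium states in \cite{TZ}.

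In higher dimension, the known results require additional structure, such as a contact form or bunching conditions which make one of the foliations $C^1$; see \cite{St,ABV,BW}. Dolgopyat \cite{D98a} conjectured that exponential mixing holds on an open and dense set of Axiom A flows. Superpolynomial mixing is known to be typical \cite{D98b,FMT}, and exponential mixing is generic for suspensions of subshifts of finite type in a H\"older topology \cite{D00}. To the best of our knowledge, it has remained open whether exponentially mixing flows are dense among smooth Axiom A flows, or among Anosov flows in dimension greater than three.

Here we show that exponential mixing holds for almost every smooth time change of any given flow. Embed $M$ in a torus $\TT^\nu=(\RR/\ZZ)^\nu$, fix $a_0\in C^\infty(M)$, and let
\begin{equation}\label{eq:v}
a=a_0+v|_M~,\qquad v(\omega)=\sum_{\ell\in2\pi\ZZ^\nu}\frac{g_\ell\cos\langle\omega,\ell\rangle+g_\ell'\sin\langle\omega,\ell\rangle}{\sqrt{W(\ell)}}~,
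\end{equation}
with independent standard Gaussian coefficients $g_\ell,g'_\ell$. We assume that the weight $W>0$ satisfies
\begin{equation}\label{eq:W}
c_N|\ell|^N\le W(\ell)\le C_N\exp(|\ell|^{1/N})\qquad\text{for every }N\ge1~.
\end{equation}
An example is $W(\ell)=\exp(\log^2(2+|\ell|))$. By the lower bound, $v$ is almost surely $C^\infty$.

\begin{thm}\label{t:1}
Assume (\ref{eq:W}). For almost every realisation of (\ref{eq:v}) such that $a>0$, the flow of $X/a$ on $\Lambda$ mixes exponentially with respect to the equilibrium state of every H\"older function.
\end{thm}

The method also yields explicit spectral gaps. For a primitive closed orbit $\gamma\subset\Lambda$, let $T_\gamma=\int_\gamma a$ be its period and $P_\gamma$ its linearised Poincar\'e map. Let $h=\Pr(0)$ be the entropy of $\psi_t|_\Lambda$, and let $\lambda^u$ be the derivative at $t=0$ of the logarithm of the unstable Jacobian of $\psi_t$. For $\re s>h$, set
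\begin{equation}\label{eq:zeta}
\zeta(s)=\exp\sum_{\gamma}\sum_{m\ge1}\frac{e^{-smT_\gamma}}{m}~,\qquad
D(s)=\exp\Big(-\sum_{\gamma}\sum_{m\ge1}\frac{e^{-smT_\gamma}}{m\,|\det(I-P_\gamma^m)|}\Big)~.
\end{equation}
These functions continue meromorphically to $\mathbb C$ (see \cite{GLP,DZ,DG}, or Section~\ref{s:det}). The zeros of $D$ are the Pollicott--Ruelle resonances.

\begin{thm}\label{t:2}
Assume (\ref{eq:W}). For almost every realisation such that $a>0$, and every $\epsilon>0$:
\begin{enumerate}
\item[(a)] $\zeta$ has finitely many zeros and poles $s_j$ in the half-plane $\re s\ge h/2+\epsilon$;
\item[(b)] if $m_j$ denotes the order of $s_j$, positive for poles and negative for zeros, then
\[ \#\{\gamma:\ T_\gamma\le T\}=\sum_j m_j\int_1^T\frac{e^{s_jt}}{t}\,dt+O\big(e^{(h/2+\epsilon)T}\big)~;\]
\item[(c)] $D$ has finitely many zeros in the half-plane $\re s\ge\frac12\Pr(-2\lambda^u)+\epsilon$.
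\end{enumerate}
\end{thm}

\begin{rmk}
Condition (\ref{eq:W}) is preserved when $v$ is multiplied by a positive constant. Taking $a=1+v/j$, $j\to\infty$, we see that the conclusions of both theorems hold on a $C^\infty$-dense set of transitive Anosov flows, and on all the basic sets of a $C^\infty$-dense set of Axiom A flows. If $X$ preserves a volume form $\Omega$, then $X/a$ preserves $a\Omega$; by Moser's theorem, density also holds among volume-preserving Anosov flows. We do not prove openness. Neither do we prove the Bowen--Ruelle conjecture that \emph{every} mixing Anosov flow mixes exponentially.
\end{rmk}

\begin{rmk}
Exponentially small relative errors in the prime orbit theorem were obtained, for special classes of flows, in \cite{PS,St,GLP,TZ}, and with an explicit exponent for generic expanding semiflows in \cite{Ts18b}. For closed hyperbolic surfaces, Selberg's trace formula gives (a), and gives (b) with $3h/4$ in place of $h/2$. Half the pressure of the doubled potential, which appears in (a) and (c), is the conjectured position of the essential spectral gap; see \cite{JN,FW}. We prove the upper bound only.
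\end{rmk}

The main idea is borrowed from the work of Chulaevsky and Sodin \cite{CS} on quasiperiodic Schr\"odinger operators. They observed that a smooth stationary process retains a conditional variance $\exp(-n^{A\eta})$ at distance $n^{-A}$, where $\eta$ is determined by the weight. When $A\eta<1$, this is much larger than any scale which is exponentially small in $n$. We apply this observation to orbit segments of length $n$ and to frequencies $|b|\ge e^{\sqrt n}$. We thus control oscillatory sums up to time $\log^2|b|$, at which all losses polynomial in $b$ are negligible. Random perturbations have been used before to decorrelate the phases of periodic orbits, in the study of trace statistics \cite{Go,Moy}.

We deduce the theorems from two propositions. Proposition~\ref{p:gen} derives them from a cancellation property of the random function $a$, and Proposition~\ref{p:src} establishes this property for (\ref{eq:v}).

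\paragraph{A general mixing theorem}
In Section~\ref{s:mod} we attach to $\Lambda$ finitely many symbolic models, which do not depend on $a$. In each of them, the letters label cross-sections to the flow. Let $\cW_n$ be the set of admissible words $w=w_0\cdots w_n$. To each $w$ there corresponds a family of orbit segments $\gamma_w(z)$ passing through the sections $w_0,\dots,w_n$, indexed by the initial point $z$ in a compact set $U_w$. Put $\tau_w(z)=\int_{\gamma_w(z)}a$; this makes sense whether or not $a$ is positive.

Throughout, $s=\alpha+\ii b$. Given finite complex measures $\mu_w$ on $U_w$, let
\begin{equation}\label{eq:SD}
\cS(s)=\sum_{w\in\cW_n}\int e^{-s\tau_w}d\mu_w~,\qquad \cD(\alpha)=\sum_{w\in\cW_n}\Big(\int e^{-\alpha\tau_w}d|\mu_w|\Big)^2~.
\end{equation}
A random function $a\in C^\infty(M)$ has square-root cancellation if, for each model and any $\epsilon,\alpha_0>0$, there is $C$ such that for all $n$ and all non-random $\mu_w$ (with $0/0=0$)
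\begin{equation}\label{eq:src}
\text{\bf (SRC)}\qquad \EE\,\frac{|\cS(s)|^2}{\cD(\alpha)}\le Ce^{\epsilon n}~,\qquad |\alpha|\le\alpha_0~,\quad|b|\ge e^{\sqrt n}~.
\end{equation}

\begin{prop}\label{p:gen}
If {\bf (SRC)} holds, then the conclusions of Theorems~\ref{t:1} and~\ref{t:2} hold almost surely on the event $\{a>0\}$.
\end{prop}

\paragraph{Cancellation for stationary processes}
The upper bound in (\ref{eq:W}) is used only in the next statement.

\begin{prop}\label{p:src}
Under the assumption (\ref{eq:W}), the random function (\ref{eq:v}) satisfies {\bf (SRC)}.
\end{prop}

\paragraph{Proof of Theorems~\ref{t:1} and~\ref{t:2}.}
The function (\ref{eq:v}) is almost surely smooth, and satisfies {\bf (SRC)} by Proposition~\ref{p:src}. Hence Proposition~\ref{p:gen} applies. \qed

\section{Transfer operators: Proof of Proposition~\ref{p:gen}}

The models are constructed in Section~\ref{s:mod}. Exponential mixing is proved in Section~\ref{s:mix}, and the assertions of Theorem~\ref{t:2} in Sections~\ref{s:det} and~\ref{s:count}. In almost sure statements, the constants $C,c$ may depend on the realisation.

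\subsection{Symbolic models}\label{s:mod}

\begin{df}
A coding consists of an irreducible two-sided subshift of finite type $(\Sigma,\sigma)$, a continuous roof function $r>0$, and a continuous finite-to-one map $\varpi$ from the suspension of $\Sigma$ under $r$ to $\Lambda$ which intertwines the suspension flow with $\varphi_t$.

Two orbits, or orbit segments, are $\delta$-close if they have increasing parametrisations which stay within distance $\delta$ of each other. Distances on $M$ are those induced from $\TT^\nu$.
\end{df}

We use three classical facts \cite{Bo72,Bo73,BR}; see also \cite{PP83} and \cite[Ch.~9 and App.~III]{PP90}.
\begin{enumerate}
\item[(B1)] There is a coding with $\Sigma$ mixing and $\varpi$ onto.
\item[(B2)] (Bowen--Manning formula.) There are finitely many codings, each carrying a sign, with the following property. For every primitive closed orbit $\gamma\subset\Lambda$, the signed number of primitive closed orbits of the suspensions which cover $\gamma$ exactly $m$ times is $1$ for $m=1$, and $0$ for $m>1$.
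\item[(B3)] (Expansiveness.) There is $\delta_0>0$ such that $\delta_0$-close full orbits in $\Lambda$ coincide.
\end{enumerate}

We turn each coding from (B1) and (B2) into a model as follows. Choose continuous Euclidean norms on $E^u$ and $E^s$ in which $D\varphi_{-t}|_{E^u}$ and $D\varphi_t|_{E^s}$ have norm at most $e^{-ct}$ for $t\ge0$. For $p\in\Lambda$, identify $\RR^d=\RR^{d_u}\times\RR^{d_s}$ with $E^u_p\times E^s_p$, isometrically on each factor. The exponential map then defines a smooth cross-section $\iota_p$ on a ball of fixed radius. For $\min r\le t\le\max r$, the Poincar\'e map from $\iota_p$ to $\iota_{\varphi_tp}$ is uniformly $C^2$ near the origin, and its differential at the origin has the form
\begin{equation}\label{eq:A}
A=A^u\oplus A^s~,\qquad\|(A^u)^{-1}\|,\ \|A^s\|\le\vartheta^2<1~,\qquad\|A^{\pm1}\|\le C~.
\end{equation}
Fix $\epsilon_0>0$, small in terms of these constants. Then fix a sufficiently small closed ball $B\subset\RR^d$ about the origin, of radius less than $1/4$. Finally, pass to a higher block presentation of $\Sigma$, so that $r$ and $\varpi(\cdot,0)$ vary sufficiently little on each cylinder $\{x_0=i\}$. Let $\iota_i$ be the section at some point of the image of this cylinder. By the continuity of the splitting, we obtain:
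\begin{enumerate}
\item[(M1)] For each admissible pair $ij$ there are smooth maps $t_{ij}:B\to(0,\infty)$ and $f_{ij}:B\to\RR^d$ such that $\varphi_{t_{ij}(z)}\iota_i(z)=\iota_j(f_{ij}z)$ and $\|Df_{ij}-A_{ij}\|\le\epsilon_0$, with $A_{ij}$ as in (\ref{eq:A}).
\item[(M2)] The segments $\gamma_{ij}(z)=\varphi_{[0,t_{ij}(z)]}\iota_i(z)$, $z\in B$, are pairwise $\delta_0/3$-close.
\item[(M3)] Sliding $\varpi(x,0)$ along the flow to the section $x_0$ gives a point $\pi(x)=\iota_{x_0}(z(x))$, where $z:\Sigma\to\frac12B$ is continuous and $f_{x_0x_1}z(x)=z(\sigma x)$.
\end{enumerate}
For $w\in\cW_n$, let $U_w$ be the set of $z\in B$ whose successive images under $f_{w_0w_1},\dots,f_{w_{n-1}w_n}$ lie in $B$. Let $f_w$ be the composition of these maps, and $\gamma_w(z)$ the concatenation of the corresponding segments. Put $\varepsilon_{ij}=\operatorname{sign}\det A^u_{ij}$, and let $\varepsilon_w$ be the product of these signs along $w$. We write $\tau(x)=\tau_{x_0x_1}(z(x))$, and $S_n$ for Birkhoff sums.

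If $a>0$, the map $(x,u)\mapsto\psi_u\pi(x)$ is a finite-to-one semiconjugacy from the suspension under $\tau$ to $\psi_t$. It therefore preserves the entropy of invariant measures. For a H\"older function $\phi$ on $\Lambda$, put $\bar\phi(x)=\int_0^{\tau(x)}\phi(\psi_u\pi(x))\,du$. By Abramov's formula and the variational principle, the pressure $P$ on $\Sigma$ satisfies
\begin{equation}\label{eq:press}
P(\bar\phi-\beta\tau)<0\qquad\text{for }\beta>\Pr(\phi)~.
\end{equation}
For the model (B1), the equilibrium state of $\phi$ is the image of the suspended Gibbs measure of $\bar\phi-\Pr(\phi)\tau$; see \cite{BR}.

Call $\Delta\in\mathbb C^d$ unstable if $|\Delta^u|\ge|\Delta^s|$, and stable otherwise. Suppose $|\Delta'-A\Delta|\le2\epsilon_0|\Delta|$ with $A$ as in (\ref{eq:A}). Since $\epsilon_0$ is small,
\begin{equation}\label{eq:cone}
\begin{split}
\Delta\text{ unstable}\ &\Longrightarrow\ \Delta'\text{ unstable and }|\Delta^u|\le\vartheta|\Delta'^u|~,\\
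\Delta'\text{ stable}\ &\Longrightarrow\ \Delta\text{ stable and }|\Delta'^s|\le\vartheta|\Delta^s|~.
\end{split}
\end{equation}

\begin{lemma}\label{l:dist}
The following holds uniformly in $n$ and $w\in\cW_n$.
\begin{enumerate}
\item The functions $z(\cdot)$ and $\tau$ are H\"older, and the oscillation of $\tau_w$ on $U_w$ is bounded.
\item If $w_0=w_n$, the only fixed point of $f_w$ in $U_w$ is $z(x)$, where $x$ is the periodic sequence defined by $w$. At this point, $Df_w$ has no eigenvalues with modulus in $(\vartheta^n,\vartheta^{-n})$, and $\det(I-Df_w)$ has the sign $(-1)^{d_u}\varepsilon_w$.
\item $\int_{U_w}\|\wedge^kDf_w\|\,dz\le C$ for $0\le k\le d$.
\item If $a>0$ and $x_0\cdots x_n=w$, then $\operatorname{vol}U_w\le C\exp(-S_n\bar\lambda^u(x))$.
\end{enumerate}
\end{lemma}

\begin{proof}
As $B$ is convex, (\ref{eq:cone}) applies to the differences $\Delta_m$ between the $m$-th images of two points of $U_w$. Hence
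\begin{equation}\label{eq:two}
|\Delta_m|\le2\vartheta^m|\Delta_0^s|+2\vartheta^{n-m}|\Delta_n^u|~,\qquad0\le m\le n~.
\end{equation}
This gives item 1. Applying (\ref{eq:cone}) to the difference of two fixed points, and to eigenvectors, we get the first two claims of item 2. The eigenvalues stay off the unit circle when each factor of $Df_w$ is deformed linearly to $A_{ij}$. The sign can therefore be computed for the block-diagonal product, where it is as stated.

By (\ref{eq:two}), the graph of $f_w$ over $U_w$ is parametrised by $(z^s,(f_wz)^u)$ with a bounded Lipschitz constant. Thus its $d$-dimensional measure is bounded. Its area element dominates every minor of $Df_w$, which proves item 3.

Again by (\ref{eq:two}), the map $z^u\mapsto(f_wz)^u$ is injective on each slice $z^s=\mathrm{const}$ of $U_w$. Its Jacobian is a product of one-step Jacobians along the images of $\RR^{d_u}$, which are graphs of linear maps of norm at most $1$. Each $Df_{ij}$ acts on such graphs as a uniform contraction, with Lipschitz dependence on the base point. So the $m$-th graph is exponentially close, in $\min(m,n-m)$, to the unstable space in the section at $z(\sigma^mx)$. The Jacobian is thus comparable to $\exp S_n\bar\lambda^u(x)$, and item 4 follows by Fubini's theorem.
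\end{proof}

\subsection{Decay of correlations}\label{s:mix}

Here $\Sigma$ is the model (B1), and $\Sigma^+$ is the one-sided shift. Fix an admissible past for each letter, and let $\hat x$ be the sequence $x_0x_1\cdots$ completed by the past of $x_0$. Following Sinai, put
\[ U(x)=\sum_{j\ge0}\big(\tau(\sigma^jx)-\tau(\sigma^j\hat x)\big)~,\qquad\tau^+=\tau+U\circ\sigma-U~.\]
Then $U$ is H\"older, $\tau^+$ is a H\"older function on $\Sigma^+$ \cite[Ch.~1]{PP90}, and
\begin{equation}\label{eq:sinai}
S_n\tau^+(y)=S_{2n}\tau(\hat y)-S_n\tau(\widehat{\sigma^ny})+O(\vartheta^n)~.
\end{equation}
For a real H\"older function $\Phi$ on $\Sigma^+$, let
\[ \cL_sF(x)=\sum_{\sigma y=x}e^{\Phi(y)-s\tau^+(y)}F(y)~.\]
Every Gibbs measure $\mathfrak m$ with a H\"older potential comes from a function $\Phi$ which is normalised, i.e.\ $\cL_01=1$ and $\cL_0^*\mathfrak m=\mathfrak m$. Let $|F|_\theta$ be the least constant such that $|F(x)-F(y)|\le|F|_\theta\theta^l$ whenever $x$ and $y$ share their first $l\ge1$ letters, and let $\|F\|_\theta=\|F\|_\infty+|F|_\theta$.

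\begin{prop}\label{p:dol}
Assume {\bf (SRC)}. Almost surely, for every normalised H\"older $\Phi$ there are $\theta\in(0,1)$ and $C,c,b_0>0$ such that $\|\Phi\|_\theta,\|\tau^+\|_\theta<\infty$ and
\[ \|\cL_s^m\|_\theta\le|b|^Ce^{-cm}~,\qquad m\ge0~,\quad|\alpha|\le c~,\quad|b|\ge b_0~.\]
\end{prop}

The passage from such a bound to (\ref{eq:mix}) is due to \cite{Po,D98a}. We recall it before proving the proposition.

\begin{proof}[Proof of exponential mixing]
For real $b\ne0$, the spectral radius of $\cL_{\ii b}$ is less than $1$. Otherwise $e^{-\ii b\tau^+}$ would be multiplicatively cohomologous to a constant \cite[Ch.~4]{PP90}. The same would then hold for all integer multiples of $b$, contrary to Proposition~\ref{p:dol}. Near $s=0$, the operator has a simple leading eigenvalue $1-s\bar\tau+O(s^2)$, where $\bar\tau=\int\tau\,d\mathfrak m$. Thus, in some strip $|\alpha|\le c$, the only singularity of $(I-\cL_s)^{-1}$ is a simple pole at $0$ with residue $\bar\tau^{-1}\mathfrak m(\cdot)$, and its norm grows polynomially in $b$.

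View the suspension as the quotient of $\Sigma\times\RR$ by $\Theta(x,u)=(\sigma x,u-\tau^+(x))$, mapped to $\Lambda$ by $(x,u)\mapsto\psi_{u+U(x)}\pi(x)$. Using a partition of unity, write the lifts of $F,G$ as $\sum_nf\circ\Theta^n$ and $\sum_ng\circ\Theta^n$, where $f,g$ are H\"older and supported in $|u|\le R$. For $t\ge2R+C$,
\begin{equation}\label{eq:corr}
\int(F\circ\psi_t)\,G\,d\mu=\frac1{\bar\tau}\sum_{n\ge0}\iint f(\sigma^nx,u+t-S_n\tau^+(x))\,g(x,u)\,du\,d\mathfrak m(x)~.
\end{equation}
Suppose first that $f,g$ depend only on $x_0,x_1,\dots$ and on $u$, and are smooth in $u$. Put $f_s=\int e^{-su}f(\cdot,u)\,du$. For $\alpha>0$, the two-sided Laplace transform of the right-hand side of (\ref{eq:corr}) is
\[ \bar\tau^{-1}\int f_s\,(I-\cL_s)^{-1}g_{-s}\,d\mathfrak m~.\]
Invert it and move the contour to $\alpha=-c$. The residue is the product of the means. The remainder is $O(e^{CR-ct})$ times the $\theta$-norms of a fixed number of $u$-derivatives of $f$ and $g$.

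In general, approximate $f,g$ uniformly within $O(e^{-c'm})$ by functions which depend on $x_{-m},\dots,x_m$ and are mollified in $u$ on the scale $e^{-m}$. Composition with $\Theta^m$ does not change their periodisations, and brings us to the previous case with $R\le Cm$ and norms $O(e^{Cm})$. Taking $m$ to be a small multiple of $t$, we get (\ref{eq:mix}).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:dol}]
First, we specify the event of full probability. Fix a rational $\delta\in(0,1/2)$ and a locally constant function $\Phi^*$ with rational values; there are countably many such pairs. For each $n$, consider the triples $(x,b,Q)$ in which
\begin{itemize}
\item $x$ runs over fixed representatives of the cylinders of length $\lceil\delta n\rceil$ in $\Sigma^+$;
\item $b\in e^{-\delta n}\ZZ$ and $e^{\sqrt{2n}}\le|b|\le e^{\delta n}$;
\item $Q\subset\Sigma^+$ is defined by prescribing at most $\delta n$ of the first $n$ letters.
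\end{itemize}
For large $n$ there are at most $e^{\beta n}$ triples, where $\beta=\beta(\delta)>0$ tends to $0$ with $\delta$. The sum
\[ \cS(x,b,Q)=\sum_{y\in Q,\ \sigma^ny=x}e^{S_n\Phi^*(y)-\ii bS_{2n}\tau(\hat y)}\]
has the form (\ref{eq:SD}), with words in $\cW_{2n}$ and point masses at $z(\hat y)$. By {\bf (SRC)} and the Borel--Cantelli lemma, almost surely, for all large $n$ and all triples,
\begin{equation}\label{eq:triples}
|\cS(x,b,Q)|^2\le e^{2\beta n}\sum_{\sigma^ny=x}e^{2S_n\Phi^*(y)}~.
\end{equation}

Second, we choose the parameters for a given normalised $\Phi$. Since $P(\Phi)=0$ and the equilibrium state of $2\Phi$ has positive entropy, $P(2\Phi)<0$. So $\sum_{\sigma^ny=x}e^{2S_n\Phi(y)}\le Ce^{-2c_0n}$ for some $c_0>0$. Fix $\delta$ with $4\beta<c_0$, and $\theta\in(\vartheta,1)$ such that $|\Phi|_{\theta^2}$ and $|\tau^+|_{\theta^2}$ are finite. Let $\epsilon\in(0,\delta)$ be small; the constants $C$ below do not depend on it until it is fixed. Choose $\Phi^*$ with $\|\Phi-\Phi^*\|_\theta\le\epsilon$. For $|\alpha|\le\epsilon$ and large $|b|$, put
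\[ n=\lceil\epsilon^{-1}\log|b|\rceil~,\qquad\Psi=\Phi-\Phi^*-\alpha\tau^+~,\]
so that $|b|\le e^{\epsilon n}$ and $\|\Psi\|_\theta\le C\epsilon$. Comparing corresponding preimages of two points gives the usual inequality
\begin{equation}\label{eq:LY}
\|\cL_s^mF\|_\theta\le Ce^{C\epsilon m}\big(|b|\,\|F\|_\infty+\theta^m|F|_\theta\big)~.
\end{equation}

Third, we estimate, for $\|F\|_\theta\le1$, the sum
\[ \cL_s^nF(x)=\sum_{\sigma^ny=x}e^{S_n\Phi^*(y)-\ii bS_n\tau^+(y)}\,F(y)e^{S_n\Psi(y)}~.\]
Replace $x$ by its representative, using (\ref{eq:LY}). Then replace $b$ by the nearest point of $e^{-\delta n}\ZZ$, and $S_n\tau^+$ by the main term of (\ref{eq:sinai}). The total error is at most $Cne^{C\epsilon n}(\theta^{\delta n}+e^{-\delta n})$. The term $S_n\tau(\hat x)$ contributes a common factor of modulus one.

Write $F=\sum_{l\ge1}F_l$ and $e^\Psi=\sum_{l\ge0}G_l$, where $G_0=1$, the functions $F_l,G_l$ depend on the first $l$ letters, and $|F_l|\le C\theta^l$, $|G_l|\le C\epsilon\theta^l$ for $l\ge1$. Then $Fe^{S_n\Psi}$ is the sum of the terms
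\[ H=F_l\prod_{j=0}^{n-1}G_{l_j}\circ\sigma^j~,\qquad\text{and}\qquad\sum_H\|H\|_\infty\,\theta^{-\operatorname{ord}H/2}\le Ce^{C\epsilon n}~,\]
where $\operatorname{ord}H=l+\sum_jl_j$. Since $\sum_{\sigma^ny=x}e^{S_n\Phi^*(y)}\le e^{\epsilon n}$, the terms of order greater than $\delta n$ contribute at most $Ce^{C\epsilon n}\theta^{\delta n/2}$. Any other term depends on at most $\delta n$ letters. On $\sigma^{-n}x$ it is a combination of at most $e^{\beta n}$ indicators of sets $Q$, with coefficients bounded by $\|H\|_\infty$. By (\ref{eq:triples}), these terms contribute at most $Ce^{C\epsilon n+2\beta n-c_0n}$. Altogether,
\[ \|\cL_s^nF\|_\infty\le Ce^{C\epsilon n-c_1n}~,\]
where $c_1>0$ does not depend on $\epsilon$.

Now (\ref{eq:LY}) yields $\|\cL_s^{2n}\|_\theta\le Ce^{C\epsilon n}(e^{-c_1n}+\theta^n)$. Fix $\epsilon$ so small that this is at most $e^{-c_2n}$, with $c_2>0$, for large $n$. For general $m$, divide by $2n$ and apply (\ref{eq:LY}) to the remainder. As $e^n\le e|b|^{1/\epsilon}$, the loss is polynomial in $|b|$.
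\end{proof}

\subsection{Dynamical determinants}\label{s:det}

Now $\Sigma$ is any of the models (B2), and $a>0$. We use Ruelle's operators on differential forms \cite{Ru76}, and split them into a triangular and a trace class part as in \cite{BT} (see also \cite{Ki}). We give the details, since the dependence on $b$ matters.

Regard $B$ as a subset of $\TT^d$. Fix a smooth function $0\le\chi\le1$, supported in the interior of $B$ and equal to $1$ on $\frac12B$. For $0\le k\le d$, define an operator on families $u=(u_i)$ of $k$-forms on $\TT^d$ by
\[ (\cM_su)_i=\sum_{j:\ ij\in\cW_1}\varepsilon_{ij}\,\chi\cdot(\chi\circ f_{ij})\,e^{-s\tau_{ij}}f_{ij}^*u_j~.\]
We also need the unsigned operator, for which $k=0$ and the signs are omitted. Set $\alpha_*=h/2$ for the signed operators, and $\alpha_*=\frac12\Pr(-2\lambda^u)$ for the unsigned one. In the Fourier basis, $\cM_s^n$ consists of blocks $\cM_s^n(\xi',\xi)$ of fixed finite size, indexed by $\xi,\xi'\in2\pi\ZZ^d$. We write $\langle\xi\rangle=1+|\xi|$.

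\begin{lemma}\label{l:split}
For any $\alpha_0$ there is a Hilbert space $\cH$, defined by a weight on the Fourier coefficients which lies between $c\langle\xi\rangle^{-C}$ and $C\langle\xi\rangle^C$, and a decomposition $\cM_s=\cT_s+\cK_s$, analytic in $|\alpha|<\alpha_0$, such that:
\begin{enumerate}
\item $\|\cT_s\|_\cH\le1/4$;
\item in the normalised Fourier basis of $\cH$, the entries of $\cK_s$ are at most $C\langle s\rangle^C(\langle\xi\rangle+\langle\xi'\rangle)^{-2d-1}$; in particular, the trace norm of $\cK_s$ is at most $C\langle s\rangle^C$;
\item with $w=x_0\cdots x_n$, and with $\varepsilon_w$ omitted in the unsigned case,
\begin{equation}\label{eq:trace}
\tr(\cM_s^n-\cT_s^n)=\sum_{\sigma^nx=x}\varepsilon_w\,e^{-sS_n\tau(x)}\frac{\tr\wedge^kDf_w(z(x))}{|\det(I-Df_w(z(x)))|}~.
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
Let $E(0)=0$, $E(\xi)=\log|\xi^u|$ for unstable $\xi\ne0$, and $E(\xi)=-\log|\xi^s|$ for stable $\xi$. Put $\lev\xi=\lfloor E(\xi)/c_3\rfloor$, where $c_3=\min(1,\log\frac1\vartheta)$. Non-zero lattice vectors have length at least $2\pi$. Hence, by (\ref{eq:cone}),
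\begin{equation}\label{eq:lev}
\xi\ne0~,\quad|\xi'-A_{ij}^{\mathsf T}\xi|\le2\epsilon_0|\xi|\quad\Longrightarrow\quad\lev\xi'>\lev\xi~.
\end{equation}
Let $\cT_s$ consist of the blocks with $\lev\xi'>\lev\xi$, and $\cK_s$ of the others. Let $\|u\|_\cH^2=\sum_\xi R^{-2\lev\xi}|\hat u(\xi)|^2$, with a large constant $R$.

The norm of $\cM_s$ in $L^2$ is at most some $C_0$, uniformly in the strip. The part of $\cM_s$ which raises the level by exactly $m$ is an orthogonal sum of compressions of $\cM_s$, so its norm in $\cH$ is at most $C_0R^{-m}$. Thus $\|\cT_s\|_\cH\le C_0/(R-1)\le1/4$ for large $R$.

The entries of $\cM_s(\xi',\xi)$ are integrals of $e^{-s\tau_{ij}(z)}e^{\ii\langle\xi,f_{ij}z\rangle-\ii\langle\xi',z\rangle}$ against fixed smooth functions supported inside $B$. If $\lev\xi'\le\lev\xi$, then (\ref{eq:lev}) and (M1) show that $|\xi'-Df_{ij}^{\mathsf T}\xi|\ge c(|\xi|+|\xi'|)$ on $B$. Integrating by parts $N$ times, we bound the entry by $C_N\langle s\rangle^N(\langle\xi\rangle+\langle\xi'\rangle)^{-N}$. For $N$ large in terms of $R$, this gives item 2. Analyticity follows from these bounds, since the entries are entire in $s$.

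Smooth forms are continuously embedded in $\cH$ and are preserved by $\cM_s$, so the entries of $\cM_s^n$ can be computed by composing the original operators. The diagonal blocks of $\cT_s^n$ vanish, and $\cM_s^n-\cT_s^n$ is of trace class. Its trace therefore equals
\[ \lim_{t\to+0}\sum_\xi e^{-t|\xi|^2}\tr\cM_s^n(\xi,\xi)=\lim_{t\to+0}\sum_{w:\ w_0=w_n}\varepsilon_w\int\chi_w\,e^{-s\tau_w}\,(\tr\wedge^kDf_w)\;p_t(f_wz-z)\,dz~.\]
Here $p_t$ is the heat kernel of $\TT^d$, and $\chi_w$ is the product of the cut-offs along the orbit, which is supported in $U_w$. By Lemma~\ref{l:dist}, $f_wz-z$ has a single zero there. It is non-degenerate, and $\chi_w=1$ at it by (M3). This proves (\ref{eq:trace}).
\end{proof}

The Fredholm determinant $\det(I-y\cK_s(I-y\cT_s)^{-1})$ is analytic for $|y|<4$ and $|\alpha|<\alpha_0$. For small $y$ it equals $\exp(-\sum_n\frac{y^n}n\tr(\cM_s^n-\cT_s^n))$. Consequently,
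\begin{equation}\label{eq:det}
\det\big(I-\cK_s(I-\cT_s)^{-1}\big)=\exp\Big(-\sum_{n\ge1}\frac1n\tr(\cM_s^n-\cT_s^n)\Big)\ne0
\end{equation}
whenever the traces decay exponentially in $n$. This is the case for $\alpha>h$ by (\ref{eq:press}), because the fraction in (\ref{eq:trace}) is bounded by item 2 of Lemma~\ref{l:dist}. The same item and the identity $\sum_k(-1)^k\tr\wedge^kA=\det(I-A)$ give, for the signed operators,
\begin{equation}\label{eq:Zn}
Z_n(s):=\sum_{\sigma^nx=x}e^{-sS_n\tau(x)}=\sum_{k=0}^d(-1)^{k+d_u}\tr(\cM_s^n-\cT_s^n)\big|_{k\text{-forms}}~.
\end{equation}
By (B2), $\log\zeta$ is the signed sum of the series $\sum_nZ_n/n$ over the models. Likewise, $\log D$ is the signed sum of the exponents in (\ref{eq:det}) for the unsigned operators. Thus $\zeta$ and $D$ are finite products of the determinants (\ref{eq:det}) and their reciprocals. As $\alpha_0$ is arbitrary, they are meromorphic in $\mathbb C$.

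\begin{prop}\label{p:tr}
Assume {\bf (SRC)}. Almost surely on $\{a>0\}$, for every $\epsilon>0$ there are $C,c,b_0>0$ such that
\[ |\tr(\cM_s^n-\cT_s^n)|\le|b|^Ce^{-cn}~,\qquad n\ge1~,\quad\alpha_*+\epsilon\le\alpha\le h+2~,\quad|b|\ge b_0~.\]
\end{prop}

By (\ref{eq:det}), the determinants do not vanish in this region. Hence the zeros and poles of $\zeta$ and $D$ with $\alpha\ge\alpha_*+\epsilon$ lie in a compact set, which proves parts (a) and (c) of Theorem~\ref{t:2}.

\begin{proof}[Proof of Proposition~\ref{p:tr}]
Each entry of $\cM_s^n(\xi',\xi)$ is a sum $\cS(s)$ as in (\ref{eq:SD}), with non-random measures $|\mu_w|\le C\|\wedge^kDf_w\|\,dz$. Let $\Omega_n=\{|\alpha|\le\alpha_0,\ |b|\ge e^{\sqrt n}\}$. By {\bf (SRC)}, for any $\delta>0$ and $\alpha_0$, the quantity
\begin{equation}\label{eq:bigsum}
\sum_n\sum_{\xi,\xi'}\sum_{\text{entries}}\frac{e^{-\delta n}}{(\langle\xi\rangle\langle\xi'\rangle)^{d+1}}\iint_{\Omega_n}\frac{|\cS(s)|^2}{\cD(\alpha)}\,\frac{d\alpha\,db}{|b|^{1+\delta}}
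\end{equation}
has finite expectation. Almost surely, it is finite for all rational $\delta$ and $\alpha_0$. Fix such a realisation, and take $\alpha_0>|\alpha_*|+h+3$.

For $\alpha\ge\alpha_*+\epsilon/2$ we have $\cD(\alpha)\le Ce^{-cn}$. In the signed case this follows from items 1 and 3 of Lemma~\ref{l:dist} and from (\ref{eq:press}) with $\phi=0$. In the unsigned case we use items 1 and 4, and $\phi=-2\lambda^u$. Take $\delta<c/2$ in (\ref{eq:bigsum}), and apply the mean value inequality to $|\cS|^2$ on discs of a small fixed radius. With new constants, we obtain
\begin{equation}\label{eq:entries}
\|\cM_s^n(\xi',\xi)\|\le C\big(|b|\langle\xi\rangle\langle\xi'\rangle\big)^Ce^{-cn}~,\qquad0\le n\le N:=\lfloor\log^2(|b|/2)\rfloor~,
\end{equation}
for $s$ in the required region. We may assume that $c<\log2$.

Let $\Pi$ be the projection onto the frequencies $|\xi|\le|b|^{C_1}$. Put $\mathcal F=\Pi\cK_s\Pi$ and $\mathcal A=\cM_s-\mathcal F$. By Lemma~\ref{l:split}, if $C_1$ and $b_0$ are large, then $\|\mathcal A\|_\cH\le1/2$ and $\|\mathcal F\|_\cH\le|b|^C$. By (\ref{eq:entries}), $\|\Pi\cM_s^m\Pi\|_\cH\le|b|^Ce^{-cm}$ for $m\le N$. Expand $(\mathcal A+\mathcal F)^n$, and group the terms according to the first and the last occurrence of $\mathcal F$:
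\[ \cM_s^n=\mathcal A^n+\sum_{i+j=n-1}\mathcal A^i\mathcal F\mathcal A^j+\sum_{i+j+m=n-2}\mathcal A^i\mathcal F\,(\Pi\cM_s^m\Pi)\,\mathcal F\mathcal A^j~.\]
Thus $\|\cM_s^n\|_\cH\le|b|^Ce^{-cn}$ for $n\le N$. Since $N/\log|b|\to\infty$, we have $\|\cM_s^N\|_\cH\le e^{-cN/2}$ for large $|b|$. Therefore $\|\cM_s^n\|_\cH\le|b|^Ce^{-cn/2}$ for \emph{all} $n$. It remains to take trace norms in
\[ \cM_s^n-\cT_s^n=\sum_{i+j=n-1}\cT_s^i\,\cK_s\,\cM_s^j~.\qedhere\]
\end{proof}

\subsection{Counting closed orbits}\label{s:count}

We prove part (b) of Theorem~\ref{t:2}. The function $Z_n$ also has the form (\ref{eq:SD}), with unit point masses and $\cD(\alpha)=Z_n(2\alpha)$. So the analogue of (\ref{eq:bigsum}) for $Z_n$ is almost surely finite. Fix $\alpha_1\in(h/2,h/2+\epsilon/2)$, where we may assume $\epsilon<h$. We claim that for every $\delta>0$
\begin{equation}\label{eq:mean}
\sum_n\int_{\alpha_1}^{h+2}\int_{|b|\ge b_0}|Z_n(s)|\,\frac{db\,d\alpha}{|b|^{1+\delta}}<\infty~.
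\end{equation}
It suffices to consider small $\delta$. The contribution of $|b|\ge e^{\sqrt n}$ is exponentially small in $n$, by the analogue of (\ref{eq:bigsum}), the bound $Z_n(2\alpha)\le Ce^{-cn}$, and the Cauchy--Schwarz inequality. For $b_0\le|b|\le e^{\sqrt n}$, Proposition~\ref{p:tr} and (\ref{eq:Zn}) give $|Z_n|\le Ce^{C\sqrt n-cn}$. This proves the claim.

Choose $\alpha_2\in(\alpha_1,h/2+\epsilon/2)$ so that $\zeta$ has no zeros or poles on the line $\alpha=\alpha_2$. Apply Cauchy's estimate to $\log\zeta$. Proposition~\ref{p:tr} shows that $\zeta'/\zeta$ grows polynomially as $|b|\to\infty$ in the strip $\alpha_2\le\alpha\le h+1$, and (\ref{eq:mean}) shows that
\begin{equation}\label{eq:line}
\int_\RR\Big|\frac{\zeta'}{\zeta}(\alpha_2+\ii b)\Big|\,\frac{db}{\langle b\rangle^{1+\delta}}<\infty~.
\end{equation}
Let $\mathcal N(T)=\sum_{\gamma,m:\ mT_\gamma\le T}T_\gamma$. Let $q$ be a smooth probability density supported in $[-1,1]$, and $\tilde q(s)=\int q(u)e^{su}du$. For $0<\eta\le1$, Laplace inversion gives
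\[ \mathcal N_\eta(T):=\int\mathcal N(T+\eta u)\,q(u)\,du=-\frac1{2\pi\ii}\int_{\alpha=h+1}\frac{\zeta'}\zeta(s)\,\tilde q(\eta s)\,\frac{e^{sT}}s\,ds~.\]
Move the contour to $\alpha=\alpha_2$. On this line $|\tilde q(\eta s)|\le C(\eta\langle b\rangle)^{-\delta}$, so by (\ref{eq:line})
\[ \mathcal N_\eta(T)=\sum_{\re s_j>\alpha_2}m_j\frac{e^{s_jT}}{s_j}+O\big(\eta e^{hT}+\eta^{-\delta}e^{\alpha_2T}\big)~,\]
the sum being over the zeros and poles of $\zeta$. Also, $\mathcal N_\eta(T-\eta)\le\mathcal N(T)\le\mathcal N_\eta(T+\eta)$. Taking $\eta=e^{-hT}$ and $\delta<\epsilon/(2h)$, we obtain the same expansion for $\mathcal N(T)$ with the error $O(e^{(h/2+\epsilon)T})$. This error absorbs the terms with $\re s_j<h/2+\epsilon$. It also absorbs the terms of $\mathcal N$ with $m\ge2$, whose sum is at most $T\,\#\{\gamma:T_\gamma\le T/2\}$. Partial summation yields (b). The proof of Proposition~\ref{p:gen} is complete. \qed

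\section{Local non-determinism and cancellation}

We expand $|\cS|^2$ as a sum over pairs of orbit segments. If the segments of a pair are at Hausdorff distance greater than $n^{-A}$, the variance bound of Section~\ref{s:lnd} makes their contribution negligible. The remaining pairs are counted in Section~\ref{s:res}. All the constants in this section are non-random.

\subsection{An interpolation bound for orbit segments}\label{s:lnd}

The next lemma adapts the interpolation bound of \cite{CS} to integrals along orbits. As there, the proof combines Karhunen's duality argument \cite{Kar} with a compactly supported function whose Fourier transform decays fast.

\begin{lemma}\label{l:lnd}
For every $\eta>0$, the following holds for sufficiently small $\rho$. If $\gamma,\gamma'$ are orbit segments of duration at least $1$, and their Hausdorff distance exceeds $\rho$, then
\[ \Var\Big(\int_{\gamma'}v-\int_\gamma v\Big)\ge\exp(-\rho^{-\eta})~.\]
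\end{lemma}

\begin{proof}
For a finite real measure $m$ on $\TT^\nu$, we have $\Var\int v\,dm=\sum_\ell|\hat m(\ell)|^2/W(\ell)$. By Parseval's identity and the Cauchy--Schwarz inequality, for smooth $g$
\begin{equation}\label{eq:kar}
\Big|\int g\,dm\Big|^2\le\Var\Big(\int v\,dm\Big)\sum_\ell|\hat g(\ell)|^2W(\ell)~.
\end{equation}
Fix $g_*\ge0$ supported in the unit ball of $\RR^\nu$, with $g_*(0)>0$ and $|\hat g_*(\lambda)|\le Ce^{-c\sqrt{|\lambda|}}$. One can take the infinite convolution of the normalised indicators of centred cubes with sides $c'j^{-2}$, $j\ge1$; cf.\ \cite[Proposition 3.2]{CS}.

We may assume that some $p\in\gamma'$ is at distance greater than $\rho$ from $\gamma$. Put $g=g_*((\cdot-p)/\rho)$. Then $\int_\gamma g=0$, whereas $\int_{\gamma'}g\ge c\rho$, since $g\ge0$ and $X$ is bounded. Next, $|\hat g(\ell)|\le Ce^{-c\sqrt{\rho|\ell|}}$, which is at most $Ce^{-c|\ell|^{1/4}}$ for $|\ell|\ge\rho^{-2}$. By (\ref{eq:W}), for every $N\ge5$,
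\[ \sum_\ell|\hat g(\ell)|^2W(\ell)\le C_N\,\rho^{-2\nu}\exp(\rho^{-2/N})~.\]
Take $N>2/\eta$ and apply (\ref{eq:kar}).
\end{proof}

\subsection{The number of resonant words}\label{s:res}

\begin{lemma}\label{l:res}
For every $\epsilon>0$ there is $A>0$ such that the following holds for large $n$. Given $w\in\cW_n$ and $z\in U_w$, there are at most $e^{\epsilon n}$ words $w'\in\cW_n$ for which some segment $\gamma_{w'}(z')$ lies within distance $n^{-A}$ of $\gamma_w(z)$.
\end{lemma}

\begin{proof}
We first show that two words $u,u'\in\cW_L$ coincide if they have the same first letter, the same last letter, and a pair of $\delta_0/3$-close segments. By irreducibility, one and the same path completes $u$ and $u'$ to loops. By (M2), every bi-infinite concatenation of these two loops codes an orbit which is $\delta_0$-close to the closed orbit coded by the first loop. By (B3), all these orbits coincide. If $u\ne u'$, then uncountably many orbits of the suspension are mapped onto one closed orbit. This is impossible, as the coding is finite-to-one.

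Let $p$ be the initial point of $\gamma_w(z)$. Put $L=\lfloor cA\log n\rfloor$, where $c>0$, independent of $A$, is so small that the flow expands distances by at most $Cn^{A/2}$ in time $L\max t_{ij}$. Cut $w'$ into $\lfloor n/L\rfloor$ consecutive words from $\cW_L$ and a remainder. The part of $\gamma_{w'}(z')$ corresponding to one of these words starts within $n^{-A}$ of $\gamma_w(z)$. It is therefore $Cn^{-A/2}$-close to a segment $\varphi_{[t,t']}p$ with $0\le t<t'\le Cn$. For large $n$, it is $\delta_0/6$-close to such a segment with $t,t'$ in a fixed fine grid.

By the first paragraph, the word is determined by these two grid points and by its first and last letters. So it can be chosen in at most $Cn^2$ ways. The number of words $w'$ is thus at most $(Cn^2)^{n/L}C^L$, which is at most $e^{3n/(cA)}$ for large $n$. Take $A=3/(c\epsilon)$.
\end{proof}

\subsection{Proof of Proposition~\ref{p:src}}

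By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:triv}
|\cS|^2/\cD\le\#\cW_n\le e^{Cn}~,
\end{equation}
so we may assume that $n$ is large. Represent the process, in law, as
\[ v=\sqrt{1-n^{-4}}\;v'+n^{-2}v''~,\]
where $v',v''$ are independent copies of $v$. Then $\tau_w=\tau'_w+n^{-2}Y_w$, where $Y_w(z)=\int_{\gamma_w(z)}v''$ and $\tau_w'$ depends only on $v'$. Put
\[ m_w=e^{-\alpha\tau'_w}|\mu_w|~,\qquad M_w=m_w(U_w)~,\qquad\cD'=\sum_wM_w^2~.\]
By Fernique's theorem, the event $\|v''\|_\infty>n$ has probability at most $Ce^{-cn^2}$. By (\ref{eq:triv}), its contribution to (\ref{eq:src}) is bounded. Outside this event $|n^{-2}Y_w|\le C$, and hence $\cD\ge c\cD'$. It is therefore enough to show that
\begin{equation}\label{eq:goal}
\EE\big(|\cS|^2\,\big|\,v'\big)\le Ce^{\epsilon n}\cD'~.
\end{equation}

For centred, jointly Gaussian real variables $Y,Y'$,
\[ \Big|\EE\,e^{-n^{-2}(sY+\bar sY')}\Big|=\exp\frac{\alpha^2\Var(Y+Y')-b^2\Var(Y-Y')}{2n^4}~.\]
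As $\Var Y_w(z)\le Cn^2$, the left-hand side of (\ref{eq:goal}) is at most
\begin{equation}\label{eq:pairs}
C\sum_{w,w'}\iint\exp\Big(-\frac{b^2}{2n^4}\Var\big(Y_w(z)-Y_{w'}(z')\big)\Big)\,dm_w(z)\,dm_{w'}(z')~.
\end{equation}
Take $A$ from Lemma~\ref{l:res}. Call the pair $(w,z),(w',z')$ resonant if the Hausdorff distance between its segments is at most $n^{-A}$.

For a non-resonant pair, Lemma~\ref{l:lnd} with $A\eta=1/2$ shows that the variance in (\ref{eq:pairs}) is at least $e^{-\sqrt n}$. Since $b^2\ge e^{2\sqrt n}$, these pairs contribute at most
\[ C\exp\Big(-\frac{e^{\sqrt n}}{2n^4}\Big)\Big(\sum_wM_w\Big)^2\le C\exp\Big(Cn-\frac{e^{\sqrt n}}{2n^4}\Big)\cD'\le C\cD'~.\]

For resonant pairs, we bound the integrand by $1$. Resonance is symmetric, so at the cost of a factor $2$ we may keep only the terms with $M_{w'}\le M_w$. For fixed $(w,z)$, Lemma~\ref{l:res} leaves at most $e^{\epsilon n}$ words $w'$, each of mass at most $M_w$. Integrating in $z$ and summing over $w$, we bound the contribution of these pairs by $Ce^{\epsilon n}\sum_wM_w^2$. This proves (\ref{eq:goal}). \qed

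\begin{thebibliography}{Ts18b}\small

\bibitem[ABV]{ABV} V. Ara\'ujo, O. Butterley, P. Varandas, Open sets of Axiom A flows with exponentially mixing attractors, Proc. Amer. Math. Soc. 144 (2016).

\bibitem[BT]{BT} V. Baladi, M. Tsujii, Dynamical determinants and spectrum for hyperbolic diffeomorphisms, Contemp. Math. 469 (2008).

\bibitem[Bo72]{Bo72} R. Bowen, Periodic orbits for hyperbolic flows, Amer. J. Math. 94 (1972).

\bibitem[Bo73]{Bo73} R. Bowen, Symbolic dynamics for hyperbolic flows, Amer. J. Math. 95 (1973).

\bibitem[BR]{BR} R. Bowen, D. Ruelle, The ergodic theory of Axiom A flows, Invent. Math. 29 (1975).

\bibitem[BW]{BW} O. Butterley, K. War, Open sets of exponentially mixing Anosov flows, J. Eur. Math. Soc. 22 (2020).

\bibitem[Ch]{Ch} N. Chernov, Markov approximations and decay of correlations for Anosov flows, Ann. of Math. 147 (1998).

\bibitem[CS]{CS} V. Chulaevsky, S. Sodin, Anderson localisation in stationary ensembles of quasiperiodic operators, arXiv preprint (2019).

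\bibitem[D98a]{D98a} D. Dolgopyat, On decay of correlations in Anosov flows, Ann. of Math. 147 (1998).

\bibitem[D98b]{D98b} D. Dolgopyat, Prevalence of rapid mixing in hyperbolic flows, Ergodic Theory Dynam. Systems 18 (1998).

\bibitem[D00]{D00} D. Dolgopyat, Prevalence of rapid mixing II: topological prevalence, Ergodic Theory Dynam. Systems 20 (2000).

\bibitem[DG]{DG} S. Dyatlov, C. Guillarmou, Afterword: dynamical zeta functions for Axiom A flows, Bull. Amer. Math. Soc. 55 (2018).

\bibitem[DZ]{DZ} S. Dyatlov, M. Zworski, Dynamical zeta functions for Anosov flows via microlocal analysis, Ann. Sci. \'Ec. Norm. Sup\'er. 49 (2016).

\bibitem[FW]{FW} F. Faure, T. Weich, Global normal form and asymptotic spectral gap for open partially expanding maps, Comm. Math. Phys. 356 (2017).

\bibitem[FMT]{FMT} M. Field, I. Melbourne, A. T\"or\"ok, Stability of mixing and rapid mixing for hyperbolic flows, Ann. of Math. 166 (2007).

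\bibitem[GLP]{GLP} P. Giulietti, C. Liverani, M. Pollicott, Anosov flows and dynamical zeta functions, Ann. of Math. 178 (2013).

\bibitem[Go]{Go} L. Gossart, Flat trace statistics of the transfer operator of a random partially expanding map, Nonlinearity 33 (2020).

\bibitem[JN]{JN} D. Jakobson, F. Naud, On the critical line of convex co-compact hyperbolic surfaces, Geom. Funct. Anal. 22 (2012).

\bibitem[Kar]{Kar} K. Karhunen, Zur Interpolation von station\"aren zuf\"alligen Funktionen, Ann. Acad. Sci. Fenn. Ser. A I 142 (1952).

\bibitem[Ki]{Ki} A. Kitaev, Fredholm determinants for hyperbolic diffeomorphisms of finite smoothness, Nonlinearity 12 (1999).

\bibitem[Li]{Li} C. Liverani, On contact Anosov flows, Ann. of Math. 159 (2004).

\bibitem[Moy]{Moy} J. Moy, Smooth spectral statistics of random perturbations of Schr\"odinger operators near Anosov energy levels, arXiv:2610.09869.

\bibitem[PP83]{PP83} W. Parry, M. Pollicott, An analogue of the prime number theorem for closed orbits of Axiom A flows, Ann. of Math. 118 (1983).

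\bibitem[PP90]{PP90} W. Parry, M. Pollicott, Zeta functions and the periodic orbit structure of hyperbolic dynamics, Ast\'erisque 187--188 (1990).

\bibitem[Po]{Po} M. Pollicott, On the rate of mixing of Axiom A flows, Invent. Math. 81 (1985).

\bibitem[PS]{PS} M. Pollicott, R. Sharp, Exponential error terms for growth functions on negatively curved surfaces, Amer. J. Math. 120 (1998).

\bibitem[Ru76]{Ru76} D. Ruelle, Zeta-functions for expanding maps and Anosov flows, Invent. Math. 34 (1976).

\bibitem[Ru83]{Ru83} D. Ruelle, Flots qui ne m\'elangent pas exponentiellement, C. R. Acad. Sci. Paris 296 (1983).

\bibitem[St]{St} L. Stoyanov, Spectra of Ruelle transfer operators for Axiom A flows, Nonlinearity 24 (2011).

\bibitem[Ts18a]{Ts18a} M. Tsujii, Exponential mixing for generic volume-preserving Anosov flows in dimension three, J. Math. Soc. Japan 70 (2018).

\bibitem[Ts18b]{Ts18b} M. Tsujii, The error term in the prime orbit theorem for expanding semiflows, Ergodic Theory Dynam. Systems 38 (2018).

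\bibitem[TZ]{TZ} M. Tsujii, Z. Zhang, Smooth mixing Anosov flows in dimension three are exponentially mixing, Ann. of Math. 197 (2023).

\end{thebibliography}

\end{document}
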